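# The existence of a finite base of implications is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** A base of a finite structure is a finite set of rules that hold in it and entail every rule that holds in it. We prove that no algorithm decides whether a finite algebra has a base of quasi-identities. This solves the finite quasi-equational base problem, the analogue for implications of Tarski's finite basis problem. We then prove that no algorithm decides whether a finite structure with five binary relations has a base of existential rules. It was open whether such a base can fail to exist. In both settings, the size of a smallest base has no computable bound.

## 1. Introduction

Guimarães, Ozaki, Persia and Sertkaya [4] study how to mine, from a finite interpretation, a base of concept inclusions in the description logic $\mathcal{EL}^\bot$. They start from two questions: does a finite base exist, and how large must its rules be? We answer these questions for two general forms of implication.

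- For algebras, a *rule* is a **quasi-identity** $\forall\bar x\,(s_1=t_1\wedge\dots\wedge s_k=t_k\to s=t)$, with $k\ge0$.
- For relational structures, a *rule* is a **tuple-generating dependency** (TGD, or existential rule) $\forall\bar x\,(\varphi\to\exists\bar y\,\psi)$, where $\varphi,\psi$ are conjunctions of relational atoms.

A **base** of a finite structure $\mathbf A$ is a finite set $\Sigma$ of rules true in $\mathbf A$ such that every model of $\Sigma$ satisfies all rules true in $\mathbf A$. If this is required only of finite models, we call $\Sigma$ a **weak base**. Every base is a weak base.

### Previous results

*Relational structures.* Every finite interpretation has an $\mathcal{EL}^\bot$ base, by Baader and Distel [1, 3], and [4] computes a sufficient role depth. Hosemann, Jung, Lutz and Rudolph [5] proved that bases also exist for $\mathcal{ELI}$ and for guarded TGDs. They showed that bases need not exist for full, frontier-guarded or frontier-one TGDs. They left open whether a base always exists for unrestricted TGDs.

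*Algebras.* McKenzie [10] solved Tarski's problem by proving it undecidable whether a finite algebra has a finite base of *identities*. For *quasi-identities* there are classifications in special classes, such as groups [12], and general sufficient conditions [8, 13]. Ježek, Maróti and McKenzie [7] state the decision problem as "the finite quasi-equational base problem". Jackson [6] reduced it to the problem for identities, which is the wrong direction for deducing undecidability. To my knowledge it has remained open.

### New results

Let $W_e$ be the $e$-th recursively enumerable set.

**Theorem 1.** From $e$ one can compute a finite algebra $\mathbf A_e$, with one binary and one unary operation, such that:

- if $W_e$ is finite, then $\mathbf A_e$ has a base of quasi-identities;
- if $W_e$ is infinite, then $\mathbf A_e$ does not even have a weak base.

**Theorem 2.** From $e$ one can compute a finite structure $\mathbf I_e$, with five binary relations, that has the same two properties for TGDs. This holds whether or not equality atoms are allowed in rules.

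**Corollary 3.** In each of the two settings:

1. Having a base is $\Sigma^0_2$-hard. So neither this property nor its negation is semidecidable.
2. Having a weak base is $\Sigma^0_2$-complete.
3. No algorithm outputs a base for every input that has one, even if it may err or diverge on the other inputs.
4. For structures that have a base, no computable function of the structure bounds the size of a smallest base.

The structures $\mathbf I_e$ are description logic interpretations with five role names. So computable bounds of the kind found in [4, 5] cannot exist for existential rules. Section 7 also gives a three-vertex graph without a TGD base.

### Method and credit

Our algebra forbids directed walks between two constants. This gives one rule for each length $n$. To derive these rules from finitely many, one argues by induction along the walk, and the induction hypothesis must be expressed by an equation. We provide such an equation, but it can hold only in the presence of an element that encodes an accepting computation. A machine controls the lengths $n$ for which a walk generates that element.

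Theorem 2 follows from a general transfer theorem (Theorem 10). It converts an algebra into a relational structure in which existential quantifiers can do no more than evaluate terms.

Several tools are borrowed. Encoding positions by monotone tuples in a direct power, with an absorbing failure element, comes from McKenzie [10]. The signature changes in Section 4 are the standard product-of-sorts and matrix-power constructions; compare [9]. The operation $\triangleright$ in Section 5 and the decomposition it induces are those of Płonka sums [14].

## 2. Preliminaries

Signatures are finite, and all sorts of a structure are nonempty. We use compactness, the existence of ultrafilters, and three standard facts.

- An algebra satisfies all quasi-identities of a finite algebra $\mathbf A$ if and only if it embeds in a direct power of $\mathbf A$, the empty power included [2, §V.2]. We need "only if" just for one-sorted algebras.
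- Counter machines simulate Turing machines [11].
- The set $\{e: W_e\text{ is finite}\}$ is $\Sigma^0_2$-complete [15].

We do not require the universal variables of a TGD to occur in its body. The database convention of [5], which requires this and excludes isolated elements, gives the same results. Indeed, on structures without isolated elements, every TGD is equivalent to finitely many of that form. Moreover, each structure whose bases we study satisfies a TGD that excludes isolated elements.

**Lemma 4 (translation).** Let $\mathbf B\mapsto\mathbf B'$ send the structures of one signature to structures of another, with $\mathbf B'$ finite exactly when $\mathbf B$ is. Suppose that:

1. Each rule of either signature has a translation into finitely many rules of the other. For every $\mathbf B$, the rule holds in the appropriate one of $\mathbf B,\mathbf B'$ exactly when its translation holds in the other.
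2. The models of some finite set $\Delta$ of rules are, up to isomorphism, exactly the structures $\mathbf B'$.

Then $\mathbf A$ has a (weak) base if and only if $\mathbf A'$ has one.

*Proof.* Let $\Sigma$ be a base of $\mathbf A$. A model of $\Delta$ and of the translation of $\Sigma$ is some $\mathbf B'$ with $\mathbf B\models\Sigma$. Then $\mathbf B$ satisfies the translations of all rules true in $\mathbf A'$, so $\mathbf B'$ satisfies those rules. In the same way, the translation of a base of $\mathbf A'$ is a base of $\mathbf A$. Both arguments restrict to finite models. ∎

**Lemma 5 (equality).** Suppose that an existentially quantified conjunction of relational atoms $\varepsilon(x,y)$ defines equality in $\mathbf I$. Then allowing equality atoms in TGDs does not affect whether $\mathbf I$ has a (weak) base.

*Proof.* Given a base without equality, add $\varepsilon(x,x)$ and $\varepsilon(x,y)\to x=y$.

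Given a base with equality, replace $=$ by $\varepsilon$. Add the finitely many TGDs saying that $\varepsilon$ is an equivalence relation under which all relations are invariant. For a model $\mathbf J$ of the result, the quotient $\mathbf J/\varepsilon$ satisfies the same equality-free sentences as $\mathbf J$, and $\varepsilon$ defines equality in it. So the quotient satisfies the original base, and $\mathbf J$ satisfies all equality-free TGDs true in $\mathbf I$. Both arguments restrict to finite models. ∎

## 3. A many-sorted algebra

### The machine

From $e$, construct a deterministic counter machine that never halts, enumerates $W_e$, and enters a special state $\mathit{bell}$ once for each new element. It has a state set $Q$, an initial state $q_0\ne\mathit{bell}$, and counters $1,\dots,m$, initially zero.

A transition $\delta=(q,\mathit{op},q')$ increments a counter, decrements a positive counter, or tests that a counter is zero. Each state has either one transition, an increment, or two transitions, a decrement and a zero test of the same counter.

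Add a clock, counter $0$, that is incremented at every step. After $n$ steps the clock equals $n$ and every counter is at most $n$. Put
$$S=\{n:\text{the state after $n$ steps is }\mathit{bell}\}.$$
Then $0\notin S$, and $S$ is finite if and only if $W_e$ is finite.

### The algebra

There are five sorts: truth values $T$, vertices $V$, edges $E$, configurations $Z$, and records $R$. We define three algebras $\mathbf C,\mathbf H,\mathbf F$ with the following operations:

- $\wedge,\vee,\neg,0,1$ on $T$;
- constants $\alpha,\omega\in V$, and $\mathrm{src},\mathrm{tgt}:E\to V$;
- a constant $\mathrm{init}\in Z$, and $\mathrm{step}_\delta:Z\times E\times E\to Z$ for each transition $\delta$;
- $\mathrm{rec}:Z\times V\to R$, $\ \mathrm{blank}:V\to R$, and $\mathrm{vert}:R\to V$;
- $\chi_a:\sigma\to T$, for each sort $\sigma$ and each element $a$ of that sort in $\mathbf C$.

In all three algebras, $V=\{0,1\}$, $\alpha=0$, $\omega=1$ and $R=\{0,1\}^2$. Edges are pairs of vertices, with projections $\mathrm{src}$ and $\mathrm{tgt}$. Also $\mathrm{blank}(x)=(x,0)$ and $\mathrm{vert}(x,b)=x$. The algebras differ as follows.

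| | $T$ | $Z$ | $E$ | $\mathrm{rec}(z,x)$ |
|---|---|---|---|---|
| $\mathbf C$ | $\{0,1\}$ | $(Q\times V^{m+1})\cup\{\dagger\}$ | $V^2$ | $(x,0)$ if $z$ is accepting, otherwise $(x,1)$ |
| $\mathbf H$ | singleton | singleton | $V^2\setminus\{(0,1)\}$ | $(x,x)$ |
| $\mathbf F$ | singleton | singleton | $V^2$ | $(x,0)$ |

Here $z$ is *accepting* if $z=(q,w_0,\dots,w_m)$ with $q\neq\mathit{bell}$ and $w_0=\omega$.

This determines $\mathbf H$ and $\mathbf F$. In $\mathbf C$, the Boolean operations are the usual ones, $\chi_a$ is the indicator function of $a$, and $\mathrm{init}=(q_0,\alpha,\dots,\alpha)$.

For $\delta=(q,\mathit{op},q')$, the value $\mathrm{step}_\delta(z,e,e')$ in $\mathbf C$ is $\dagger$ unless $z=(q,w_0,\dots,w_m)$, $\mathrm{src}(e)=w_0$, and the condition in the next table holds. In that case it is obtained from $z$ by changing $q$ to $q'$, changing $w_0$ to $\mathrm{tgt}(e)$, and making the listed update.

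| $\mathit{op}$ | condition | update |
|---|---|---|
| increment $i$ | $\mathrm{src}(e')=w_i$ | $w_i:=\mathrm{tgt}(e')$ |
| decrement $i$ | $\mathrm{tgt}(e')=w_i$ | $w_i:=\mathrm{src}(e')$ |
| zero test $i$ | $w_i=\alpha$ | none |

Set
$$\mathbf A=\mathbf C\times\mathbf H\times\mathbf F.$$

### Its quasi-identities

Every algebra of this signature contains a directed graph $(V,E,\mathrm{src},\mathrm{tgt})$. For $n\ge0$, let $\pi_n$ be the quasi-identity

> if there is a directed walk of length $n$ from $\alpha$ to $\omega$, then $0=1$.

Its premise is unsatisfiable in $\mathbf H$, hence in $\mathbf A$. So $\mathbf A\models\pi_n$.

Write $x\approx y$ for the conjunction of the equations $\chi_a(x)=\chi_a(y)$ over all $a$ of the relevant sort. In $\mathbf C$ this is equality, and in $\mathbf H$ and $\mathbf F$ it is always true. Let $\Gamma_0$ be the following finite set of quasi-identities.

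- **(G1)** $T$ is a Boolean algebra. For each $x$, the elements $\chi_a(x)$ are pairwise disjoint and have join $1$. For each operation $f$ and each argument tuple $\bar a$ in $\mathbf C$,
 $$\textstyle\bigwedge_i\chi_{a_i}(x_i)\le\chi_{f^{\mathbf C}(\bar a)}(f(\bar x)).$$
- **(G2)** $x\approx y\to x=y$, in the sorts $T$ and $Z$.
- **(G3)** Edges with the same source and target are equal. Also $\mathrm{vert}(\mathrm{rec}(z,x))=x=\mathrm{vert}(\mathrm{blank}(x))$.
- **(G4)** $\mathrm{rec}(z,x)\approx\mathrm{rec}(z',x)\to\mathrm{rec}(z,x)=\mathrm{rec}(z',x)$.
- **(G5)** $\mathrm{rec}(z,x)\approx\mathrm{blank}(x)\to\mathrm{rec}(z,\alpha)=\mathrm{blank}(\alpha)$.
- **(G6)** $\mathrm{rec}(z,\mathrm{src}\,e)=\mathrm{blank}(\mathrm{src}\,e)\to\mathrm{rec}(z,\mathrm{tgt}\,e)=\mathrm{blank}(\mathrm{tgt}\,e)$.
- **(G7)** $\mathrm{rec}(z,\omega)=\mathrm{blank}(\omega)\to0=1$.
- **(G8)** $0=1\to x=y$, in every sort.

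By inspection, all of these except (G7) hold in each of $\mathbf C,\mathbf H,\mathbf F$. The premise of (G7) is unsatisfiable in $\mathbf H$. Hence $\mathbf A\models\Gamma_0$.

Let $\mathbf B\models\Gamma_0$, and let $U$ be an ultrafilter of its Boolean algebra $T$. Send each element $x$ to the unique $a$ with $\chi_a(x)\in U$. By (G1), this is a homomorphism $\mathbf B\to\mathbf C$. So such a homomorphism exists if $0\ne1$. Since ultrafilters separate the elements of $T$,
$$x\approx y\iff h(x)=h(y)\text{ for all homomorphisms }h:\mathbf B\to\mathbf C.\tag{1}$$

**Lemma 6.** Every model $\mathbf B$ of $\Gamma_0\cup\{\pi_n:n\ge0\}$ embeds in a power of $\mathbf A$.

*Proof.* If $0=1$, then $\mathbf B$ is trivial by (G8). So assume $0\neq1$. Then there is no walk from $\alpha$ to $\omega$, and in particular $\alpha\ne\omega$.

It suffices to show that $\mathbf B$ has homomorphisms to each of $\mathbf C,\mathbf H,\mathbf F$, and that together they separate its elements. Any one of them can then be completed to a homomorphism into the product. We already have homomorphisms to $\mathbf C$.

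Take any $\lambda:V^{\mathbf B}\to\{0,1\}$ with $\lambda(\alpha)=0$ and $\lambda(\omega)=1$, and any $\mu:R^{\mathbf B}\to\{0,1\}$. Let $h_{\lambda,\mu}$ collapse $T$ and $Z$, and act on vertices, edges and records by
$$x\mapsto\lambda(x),\qquad e\mapsto(\lambda(\mathrm{src}\,e),\lambda(\mathrm{tgt}\,e)),\qquad r\mapsto(\lambda(\mathrm{vert}\,r),\mu(r)).$$

*Homomorphisms to $\mathbf F$.* By (G3), $h_{\lambda,\mu}$ is a homomorphism to $\mathbf F$ whenever $\mu$ vanishes on all values of $\mathrm{rec}$ and $\mathrm{blank}$.

*A homomorphism to $\mathbf H$.* Call a vertex $x$ *marked* if $\mathrm{rec}(z,x)=\mathrm{blank}(x)$ for some $z$. By (G3), this is equivalent to $\mathrm{blank}(x)$ being a value of $\mathrm{rec}$. Define a set $X$ of vertices as follows.

- If $\alpha$ is marked, let $X$ be the set of marked vertices. No edge leaves $X$, by (G6), and $\omega\notin X$, by (G7).
- If $\alpha$ is not marked, then no vertex is marked, by (G5). Let $X$ be the set of vertices reachable from $\alpha$.

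In both cases $X$ contains $\alpha$ and all marked vertices, omits $\omega$, and has no outgoing edge. Let $\lambda$ be $0$ exactly on $X$. Put $\mu(r)=\lambda(\mathrm{vert}\,r)$ if $r$ is a value of $\mathrm{rec}$, and $\mu(r)=0$ otherwise.

Then no edge is sent to $(0,1)$, and $\mu(\mathrm{rec}(z,x))=\lambda(x)$. Also $\mu(\mathrm{blank}(x))=0$, because marked vertices lie in $X$. So $g=h_{\lambda,\mu}$ is a homomorphism to $\mathbf H$.

*Separation.* Elements of $T$ and $Z$ are separated in $\mathbf C$, by (1) and (G2). Vertices are separated in $\mathbf F$, and hence so are edges, by (G3).

Let $r\ne r'$ be records. If $r\not\approx r'$, they are separated in $\mathbf C$. If $\mathrm{vert}\,r\ne\mathrm{vert}\,r'$, they are separated in $\mathbf F$. If one of them is a value of neither $\mathrm{rec}$ nor $\mathrm{blank}$, take its indicator function as $\mu$ to separate them in $\mathbf F$.

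In the remaining case, (G3) and (G4) give, up to symmetry,
$$r=\mathrm{rec}(z,x)\approx\mathrm{blank}(x)=r'.$$
By (G5), $\alpha$ is marked, so $X$ is the set of marked vertices. The vertex $x$ is not marked, since otherwise (G4) would give $r=r'$. Hence $g(r)=(1,1)$ and $g(r')=(1,0)$. ∎

**Lemma 7.** If $n\notin S$, then $\Gamma_0$ entails $\pi_n$.

*Proof.* Let $\mathbf B\models\Gamma_0$ contain a walk with vertices $\alpha=v_0,\dots,v_n=\omega$, where the edge $e_i$ leads from $v_{i-1}$ to $v_i$. Let $\delta_1,\dots,\delta_n$ be the first $n$ transitions of the machine's run. Define
$$z_0=\mathrm{init},\qquad z_t=\mathrm{step}_{\delta_t}(z_{t-1},e_t,e'_t).$$
Here $e'_t=e_{c+1}$ if step $t$ increments a counter of value $c$, $\ e'_t=e_c$ if it decrements a counter of value $c$, and $e'_t=e_t$ if it is a zero test. These edges exist because all counter values are at most $n$.

Let $h:\mathbf B\to\mathbf C$ be a homomorphism. By induction on $t$, if the machine's configuration after $t$ steps is $(q,c_0,\dots,c_m)$, then
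$$h(z_t)=(q,h(v_{c_0}),\dots,h(v_{c_m})).$$
Since $n\notin S$ and $v_n=\omega$, the element $h(z_n)$ is accepting. This holds for every $h$, so $\mathrm{rec}(z_n,\alpha)\approx\mathrm{blank}(\alpha)$ by (1). Now apply (G5), then (G6) along the walk, and finally (G7). We obtain $0=1$. ∎

**Lemma 8.** If $n\in S$, there is a finite model $\mathbf B_n$ of $\Gamma_0$ that violates $\pi_n$ and satisfies $\pi_j$ for all $j\ne n$.

*Proof.* In $\mathbf C^n$, let $v_i=(1,\dots,1,0,\dots,0)$ be the vertex with $i$ ones, and let $e_i$ be the edge from $v_{i-1}$ to $v_i$. The vertices $v_0=\alpha,v_1,\dots,v_n=\omega$ are distinct. Let $\mathbf B_n$ be the subalgebra generated by $e_1,\dots,e_n$.

No operation produces edges, and by (G3) the operation $\mathrm{vert}$ produces no new vertices. So the graph of $\mathbf B_n$ is exactly this path. As $0\ne1$ in $\mathbf B_n$, the claims about the $\pi_j$ follow. All axioms of $\Gamma_0$ except (G7) are inherited from $\mathbf C$.

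Call $z\in Z^{\mathbf B_n}$ *clean* if none of its $n$ coordinates is $\dagger$. We claim that every clean $z$ has the form $(q,v_{c_0},\dots,v_{c_m})$, read coordinatewise, where $(q,c_0,\dots,c_m)$ is the machine's configuration after $c_0$ steps.

We argue by induction on a term for $z$. The claim holds for $\mathrm{init}$. If $z=\mathrm{step}_\delta(z',e,e')$ is clean, then $z'$ is clean and so has the stated form. The conditions defining $\mathrm{step}_\delta$ hold in every coordinate, so they hold as equalities between vertices of the path. Therefore:

- the clock, and an incremented counter, move from some $v_c$ to $v_{c+1}$;
- a decremented counter moves from some $v_c$ with $c\geq1$ to $v_{c-1}$;
- a counter tested for zero is at $v_0$.

So $\delta$ is the enabled transition, and $z$ represents the next configuration. This proves the claim.

If the premise of (G7) held for some $z$, then $z$ would be accepting in every coordinate. It would then be clean, with $c_0=n$ and $q\neq\mathit{bell}$. This contradicts $n\in S$. So (G7) holds in $\mathbf B_n$. ∎

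**Proposition 9.** If $S$ is finite, $\mathbf A$ has a base. If $S$ is infinite, $\mathbf A$ has no weak base.

*Proof.* If $S$ is finite, then $\Gamma_0\cup\{\pi_n:n\in S\}$ is a base, by Lemmas 6 and 7.

Let $S$ be infinite, and let $\Sigma$ be a finite set of quasi-identities true in $\mathbf A$. By Lemma 6 and compactness, $\Sigma$ follows from $\Gamma_0\cup\{\pi_0,\dots,\pi_k\}$ for some $k$. Choose $n\in S$ with $n>k$. Then $\mathbf B_n$ is a finite model of $\Sigma$ that violates $\pi_n$. ∎

## 4. Proof of Theorem 1

We apply Lemma 4 twice.

**One sort.** For an algebra $\mathbf B$ with sorts $1,\dots,k$, let $\mathbf B^\flat$ have universe $B_1\times\dots\times B_k$ and the following operations:

- $d(x^1,\dots,x^k)=(x^1_1,\dots,x^k_k)$;
- for each $f:\sigma_1\times\dots\times\sigma_r\to\sigma$, the operation $f^\flat(x^0,\dots,x^r)$ that returns $x^0$ with its entry $\sigma$ replaced by $f(x^1_{\sigma_1},\dots,x^r_{\sigma_r})$.

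Write $x=_\sigma y$ for the equation $d(x,\dots,y,\dots,x)=x$, with $y$ in position $\sigma$. It expresses $x_\sigma=y_\sigma$. Rules about $\mathbf B$ translate by using $f^\flat$ and $=_\sigma$. Rules about $\mathbf B^\flat$ translate entry by entry.

Let $\Delta$ state that:

- the $=_\sigma$ are equivalence relations whose intersection is equality;
- $d(x^1,\dots,x^k)=_\sigma x^\sigma$ for each $\sigma$;
- for each $f$ as above, $f^\flat(\bar x)=_\tau x^0$ whenever $\tau\ne\sigma$;
- if $x^i=_{\sigma_i}y^i$ for $1\le i\le r$, then $f^\flat(\bar x)=_\sigma f^\flat(\bar y)$.

These quasi-identities hold in every $\mathbf B^\flat$. For any model $\mathbf D$ of them, the first two items make $D\to\prod_\sigma D/{=_\sigma}$ a bijection. The last two define operations on the quotients that make it an isomorphism onto some $\mathbf B^\flat$. So Lemma 4 applies.

**Two operations.** Now let $\mathbf B$ be one-sorted, with operations of positive arity. List them as $f_1,\dots,f_k$, with repetitions so that $k\ge2$ and $k$ is at least every arity $r_j$. Let $\mathbf B^\sharp$ have universe $B^k$ and operations
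$$x\circ y=(x_2,\dots,x_k,y_1),\qquad u(x)=\big(f_j(x_1,\dots,x_{r_j})\big)_{j\le k}.$$

The term $x\circ x$ rotates $x$. So terms in $\circ$ can assemble any $k$ chosen entries of their arguments. In particular, there are terms
$$p_i(x)=(x_i,\dots,x_i),\qquad c(x^1,\dots,x^k)=(x^1_1,\dots,x^k_1).$$
For each $r$-ary operation $f$, fix $j$ with $f=f_j$ and put
$$f^\sharp(x^1,\dots,x^r)=p_j\,u\,c(x^1,\dots,x^r,x^1,\dots,x^1).$$
This term acts as $f$ on constant tuples. Rules about $\mathbf B$ translate by replacing each variable $x$ by $p_1x$ and each $f$ by $f^\sharp$. Rules about $\mathbf B^\sharp$ translate entry by entry.

Let $\Delta$ consist of the identities
$$p_ip_jx=p_jx,\qquad p_i\,c(x^1,\dots,x^k)=p_1x^i,\qquad c(p_1x,\dots,p_kx)=x,$$
$$x\circ y=c(p_2x,\dots,p_kx,p_1y),\qquad u(x)=c\big((f_j^\sharp(p_1x,\dots,p_{r_j}x))_{j\le k}\big).$$
They hold in every $\mathbf B^\sharp$. In any model of them, the fixed points of $p_1$ form an algebra $\mathbf B$ under the operations $f^\sharp$. The first line makes $x\mapsto(p_1x,\dots,p_kx)$ a bijection onto $B^k$. The second makes it an isomorphism onto $\mathbf B^\sharp$. So Lemma 4 applies again.

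Put $\mathbf A_e=(\mathbf A^\flat)^\sharp$. Theorem 1 follows from Proposition 9. ∎

The algebra $\mathbf A_e$ has **no one-element subalgebra**. Indeed, the translation of $0=1$ is an equation that fails in $\mathbf A_e$ under every assignment.

## 5. From quasi-identities to existential rules

In this section, algebras are one-sorted and their operations have positive arity.

Given $\mathbf B$, form $\mathbf B_\bot$ by adding an element $\bot$. An operation returns $\bot$ whenever one of its arguments is $\bot$. Add a binary operation $\triangleright$, with $x\triangleright y=y$ if $x\ne\bot$ and $\bot\triangleright y=\bot$. From now on, $f$ ranges over all operations, including $\triangleright$. A term has value $\bot$ exactly when one of its variables does.

Write $x\le y$ if $x=\bot$ or $x=y$. Write $x\sim y$, and call $x,y$ *compatible*, if they have a common upper bound. All operations are monotone, and
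$$x\le y\iff x\triangleright y=x,\qquad\quad x\sim y\iff x\triangleright y=y\triangleright x.\tag{2}$$

Let $I(\mathbf B)$ be the relational structure on $B\cup\{\bot\}$ with the relations
$$G_f=\{(\bar x,z):f(\bar x)\le z\}.$$

**Theorem 10.** Let $\mathbf A$ be a finite algebra with no one-element subalgebra.

1. If $I(\mathbf A)$ has a (weak) base of TGDs, then $\mathbf A$ has a (weak) base of quasi-identities.
2. If $\mathbf A$ has a base of quasi-identities, then $I(\mathbf A)$ has a base of TGDs.

### 5.1 Constraints, and the proof of part 1

A *constraint* is an expression $t\le z$ or $s\sim t$, where $s,t$ are terms and $z$ is a variable. In a relational structure, we read constraints as the following formulas:

- $x\le z$ means $G_\triangleright(x,x,z)$;
- $f(t_1,\dots,t_r)\le z$ means $\exists\bar z\,\big(\bigwedge_i t_i\le z_i\wedge G_f(\bar z,z)\big)$;
- $s\sim t$ means $\exists z\,(s\le z\wedge t\le z)$.

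By monotonicity, these formulas have their intended meaning in $I(\mathbf B)$.

A *law* is an implication with zero or more premises $s_i\sim t_i$ and a conclusion $s\sim t$, $s\le t$ or $s=t$. Laws are expressed by TGDs. For a conclusion $s\le t$, take a fresh variable $z$, add the premise $t\le z$, and conclude $s\le z$. Treat an equation as two inequalities.

Write $\bar x\triangleright t$ for $x_1\triangleright(x_2\triangleright\cdots(x_n\triangleright t))$. For a quasi-identity $\gamma:\bigwedge_i s_i=t_i\to s=t$ with variables $\bar x$, let $\gamma^\bot$ be the law
$$\textstyle\bigwedge_i s_i\sim t_i\ \to\ \bar x\triangleright s=\bar x\triangleright t.$$
Its conclusion holds automatically if some variable is $\bot$. Hence $\mathbf B\models\gamma$ if and only if $I(\mathbf B)\models\gamma^\bot$.

We next eliminate a variable $y$ from a finite set $\Psi$ of constraints. If $y$ occurs in $t$, then $t\le y$ is equivalent to $t\sim y$ in every $\mathbf B_\bot$. Make these replacements, and write
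$$\Psi=\Psi_0\ \cup\ \{l\le y:l\in\Lambda\}\ \cup\ \Theta(y).\tag{3}$$
Here $y$ does not occur in $\Psi_0$ or in the terms of $\Lambda$. It occurs in every member of $\Theta$, but never as the right side of $\le$. Put
$$\Psi^{-y}=\Psi_0\ \cup\ \{l\sim l':l,l'\in\Lambda\}\ \cup\ \bigcup_{l\in\Lambda}\Theta(l).$$

**Lemma 11.** In every $\mathbf B_\bot$, the formula $\exists y\,\Psi$ is equivalent to $\Psi^{-y}$.

*Proof.* The constraints in $\Theta$ stay true when $y$ decreases, which gives one direction. Conversely, assume $\Psi^{-y}$. If some $l\in\Lambda$ has a value other than $\bot$, give $y$ that value. Otherwise take $y=\bot$. ∎

*Proof of Theorem 10(1).* Let $\rho$ be a TGD. By Lemma 11, on the structures $I(\mathbf B)$ it is equivalent to finitely many implications from a conjunction of constraints to a constraint.

Split each implication into cases according to which variables are $\bot$. In each case, every constraint becomes true, false, or an equation in $\mathbf B$, with $\triangleright$ read as the second projection. Discard the cases with a false premise or a true conclusion. Replace a false conclusion by an equation between two fresh variables. This gives a finite set $\rho^*$ of quasi-identities such that
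$$I(\mathbf B)\models\rho\iff\mathbf B\models\rho^*\qquad\text{whenever }|B|\ge2.$$

Let $\Sigma$ be a base of $I(\mathbf A)$, and let $\Sigma^*$ be the union of the sets $\rho^*$ for $\rho\in\Sigma$. Then $\mathbf A\models\Sigma^*$. If $\mathbf B\models\Sigma^*$ and $|B|\ge2$, then $I(\mathbf B)\models\Sigma$. So $I(\mathbf B)\models\gamma^\bot$, and hence $\mathbf B\models\gamma$, for every quasi-identity $\gamma$ true in $\mathbf A$. One-element algebras satisfy all quasi-identities. Thus $\Sigma^*$ is a base. The argument restricts to finite models. ∎

### 5.2 The base for part 2

Let $\Gamma$ be a base of $\mathbf A$. Let $\Sigma$ consist of the following TGDs and laws, for all operations $f$.

- **(T1)** $\le$ is reflexive and transitive. The atom $G_f(\bar x,z)$ stays true when an $x_i$ decreases or $z$ increases.
- **(T2)** $\exists z\,G_f(\bar x,z)$, and $G_f(\bar x,z)\wedge G_f(\bar x,z')\to\exists w\,(G_f(\bar x,w)\wedge w\le z\wedge w\le z')$.
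- **(T3)** If $x,x'$ are both below both of $z,z'$, then some $w$ is above $x,x'$ and below $z,z'$.
- **(T4)** $x\sim x'\wedge G_\triangleright(x,y,z)\wedge G_\triangleright(x',y,z)\to\exists w\,(x\le w\wedge x'\le w\wedge G_\triangleright(w,y,z))$.
- **(T5)** $\exists x\,\bigwedge_f G_f(x,\dots,x,x)$.
- **(L1)** $x\triangleright x=x$, $\quad x\triangleright y\le y$, $\quad x\triangleright(y\triangleright z)=y\triangleright(x\triangleright z)$.
- **(L2)** $p\triangleright f(\bar x)=f(p\triangleright x_1,\dots,p\triangleright x_r)$, and $f(\bar x)\triangleright p=\bar x\triangleright p$.
- **(L3)** $x\sim y\to x\triangleright y=y\triangleright x$, and $(x\triangleright y)\sim(y\triangleright x)\to x\sim y$.
- **(L4)** $\bigwedge_f f(x,\dots,x)\sim x\ \to\ x\triangleright y=x$.
- **(L5)** $\gamma^\bot$, for each $\gamma\in\Gamma$.

This set is finite, and it holds in $I(\mathbf A)$. In (T2) use the witness $f(\bar x)$. In (T3) and (T4) use the larger of $x,x'$, and in (T5) use $\bot$. The premise of (L4) forces $x=\bot$, because $\mathbf A$ has no one-element subalgebra. The rest is immediate from the definitions.

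Fix a model $\mathbf J$ of $\Sigma$. We must show that it satisfies every TGD true in $I(\mathbf A)$. We complete $\mathbf J$ to an algebra, embed that algebra in a power of $\mathbf A_\bot$, and then pull solutions of constraints back to $\mathbf J$.

### 5.3 The algebra of filters

A *filter* is a nonempty, upward closed, downward directed subset of $(J,\le)$. Let $\widehat J$ be the set of filters. For filters, write $a\le b$ if $a\supseteq b$, and $a\sim b$ if $a\cap b\ne\emptyset$. Define
$$f(a_1,\dots,a_r)=\{z:\ G_f(\bar x,z)\text{ for some }\bar x\in a_1\times\dots\times a_r\}.$$
By (T1) and (T2), this set is a filter. We obtain an algebra $\widehat{\mathbf J}$ with monotone operations.

Induction on the term $t$, using directedness, gives
$$z\in t(\bar a)\iff \mathbf J\models t(\bar x)\le z\ \text{ for some }\bar x\in a_1\times\dots\times a_n.\tag{4}$$
By (T1), a witness $\bar x$ remains a witness when it decreases. So any finitely many memberships of the form (4) have a common witness. This has two consequences.

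First, a constraint holds at elements $x$ of $\mathbf J$ exactly when it holds at their principal filters ${\uparrow}x=\{z:x\le z\}$.

Second, the laws (L1)–(L5) hold in $\widehat{\mathbf J}$. To see this, suppose that the premises of a law hold at $\bar a$. Choose an element of each $s_i(\bar a)\cap t_i(\bar a)$. If the conclusion is $s\le t$, also take an arbitrary $z\in t(\bar a)$. Apply the law in $\mathbf J$ at a common witness for all these memberships. By (4), this gives $s(\bar a)\sim t(\bar a)$ or $z\in s(\bar a)$, as required.

The equivalences (2) also hold in $\widehat{\mathbf J}$. The second follows from (L3). For the first, $a\triangleright b=a$ implies $a\le b$ by (L1). Conversely, $a\le b$ implies $a\sim b$, and so
$$a=a\triangleright a\le a\triangleright b=b\triangleright a\le a.$$

**Lemma 12.** The homomorphisms $\widehat{\mathbf J}\to\mathbf A_\bot$ separate the elements of $\widehat J$.

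*Proof.* For $p\in\widehat J$, put
$$D_p=\{a:a\triangleright p=p\},\qquad K_p=\{p\triangleright a:a\in D_p\}.$$
We first show that
$$f(\bar a)\in D_p\iff\text{all }a_i\in D_p.\tag{5}$$
By (L2), $f(\bar a)\triangleright p=\bar a\triangleright p$, which gives the implication from right to left. Also by (L2), $\triangleright$ is associative. With (L1), this yields $a_i\triangleright(\bar a\triangleright p)=\bar a\triangleright p$, which gives the other implication.

So $D_p$ is a subalgebra containing $p$. By (L2), $a\mapsto p\triangleright a$ is an endomorphism. Hence $K_p$ is a subalgebra with $p\in K_p\subseteq D_p$. On $K_p$, the operation $\triangleright$ is the second projection, since for $b,b'\in K_p$,
$$b\triangleright b'=b\triangleright(p\triangleright b')=(b\triangleright p)\triangleright b'=p\triangleright b'=b'.$$

Let $\mathbf K_p$ be this algebra without $\triangleright$. By (L5) it satisfies $\Gamma$, so it embeds in a power of $\mathbf A$. For a homomorphism $h:\mathbf K_p\to\mathbf A$, define
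$$h^+(a)=\begin{cases}h(p\triangleright a)&\text{if }a\in D_p,\\ \bot&\text{otherwise.}\end{cases}$$
By (5), (L2) and the projection property, $h^+$ is a homomorphism $\widehat{\mathbf J}\to\mathbf A_\bot$.

Suppose that no homomorphism separates $a$ and $b$. We show that $a\triangleright b=a$. If $K_a=\{a\}$, this follows from (L4). Otherwise homomorphisms $h:\mathbf K_a\to\mathbf A$ exist and separate $K_a$. Each of them satisfies $h^+(b)=h^+(a)=h(a)\ne\bot$. So $b\in D_a$, and $h(a\triangleright b)=h(a)$ for all such $h$. Again $a\triangleright b=a$.

Thus $a\le b$. By symmetry, $a=b$. ∎

We call the homomorphisms $\widehat{\mathbf J}\to\mathbf A_\bot$ *coordinates*. An element $x\in J$ has the value $h({\uparrow}x)$ in coordinate $h$. By (2) and Lemma 12, an equation, inequality or compatibility holds in $\widehat{\mathbf J}$ exactly when it holds in every coordinate.

**Lemma 13.** Let $a,b$ be compatible filters. Then $a\cap b$ is a filter. Moreover,
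$$t(a\cap b)=t(a)\cap t(b)$$
for every term $t(y)$, with parameters from $\widehat J$, in which $y$ occurs.

*Proof.* The set $c=a\cap b$ is nonempty and upward closed. Given $z,z'\in c$, choose $x\in a$ and $x'\in b$ below both. Then (T3) gives an element of $c$ below both. So $c$ is a filter.

For every filter $d$ we have
$$c\triangleright d=(a\triangleright d)\cap(b\triangleright d).$$
The inclusion $\subseteq$ is clear. For $z$ in the right side, use directedness to choose $x\in a$, $x'\in b$ and $y\in d$ such that $G_\triangleright(x,y,z)$ and $G_\triangleright(x',y,z)$ hold, and $x,x'$ lie below a common element of $c$. Then (T4) gives $z\in c\triangleright d$.

Since $a,b\le c$ and $y$ occurs in $t$, the equations
$$c\triangleright t(c)=t(c),\qquad a\triangleright t(c)=t(a),\qquad b\triangleright t(c)=t(b)$$
hold in every coordinate, and hence in $\widehat{\mathbf J}$. Now take $d=t(c)$. ∎

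### 5.4 Pulling solutions back

**Lemma 14.** Let $\Psi$ be a finite set of constraints in which some variables are assigned elements of $J$ and the others are unknowns. If $\Psi$ has a solution in $\mathbf A_\bot$ in every coordinate, then it has a solution in $\mathbf J$.

*Proof.* We use induction on the number of unknowns. If there are none, the constraints hold because they hold in every coordinate.

Otherwise, choose an unknown $y$ and write $\Psi$ in the form (3). The replacements made there are valid in every coordinate, so they are valid in $\mathbf J$. By Lemma 11 and the induction hypothesis, $\Psi^{-y}$ has a solution in $\mathbf J$. Fix it. It remains to choose $y$.

If $\Lambda$ is empty, take the element given by (T5). Its value is $\bot$ in every coordinate, since $\mathbf A$ has no one-element subalgebra. So it satisfies $\Theta$.

If $\Lambda$ is nonempty, regard its members as filters by evaluating them in $\widehat{\mathbf J}$. Since $\Psi^{-y}$ holds, each of them is a solution in $\widehat{\mathbf J}$ of
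$$\Theta^+(y)=\Theta(y)\cup\{y\sim l:l\in\Lambda\}.$$
By (2), each member of $\Theta^+$ is equivalent to an equation in which $y$ occurs on both sides. By Lemma 13, the intersection of two compatible solutions is therefore a solution. Every solution is compatible with every $l\in\Lambda$. Intersecting one member at a time, we find that $c=\bigcap_{l\in\Lambda}l$ is a filter that solves $\Theta^+$.

The statement $\Theta(c)$ is certified by finitely many memberships of the form (4), because $y$ is never the right side of $\le$. A common witness gives an element $y\in c$ that satisfies $\Theta$ in $\mathbf J$. Finally, $y\in l$ means $l\le y$, for each $l\in\Lambda$. So $\Psi$ holds. ∎

*Proof of Theorem 10(2).* Let $\varphi(\bar x)\to\exists\bar y\,\psi(\bar x,\bar y)$ be true in $I(\mathbf A)$, and suppose that $\mathbf J\models\varphi(\bar x)$. By (T1), each atom $G_f(\bar w,z)$ is equivalent to the constraint $f(\bar w)\le z$. So $\varphi$ holds in every coordinate, and hence $\psi$ has a solution in every coordinate. By Lemma 14, $\psi$ has a solution in $\mathbf J$. Thus $\Sigma$ is a base. ∎

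## 6. Proofs of Theorem 2 and Corollary 3

By Theorems 1 and 10, $I(\mathbf A_e)$ has a base if $W_e$ is finite, and no weak base otherwise. It has two ternary relations, $G_\circ$ and $G_\triangleright$, and one binary relation, $G_u$. It remains to make all relations binary.

For a structure $\mathbf J$ of this signature, let $\mathbf J'$ have domain $J^2$ and five binary relations:

- $P_1,P_2$, the graphs of the functions $p_i(x_1,x_2)=(x_i,x_i)$;
- $G'=\{((a,b),(c,c)):G(a,b,c)\}$, for $G=G_\circ$ and $G=G_\triangleright$;
- $G'_u=\{((a,a),(c,c)):G_u(a,c)\}$.

For the moment, allow equality in TGDs. Rules about $\mathbf J'$ translate entry by entry. Rules about $\mathbf J$ translate by restricting all variables to the diagonal $K=\{x:P_1(x,x)\}$, replacing $G_u$ by $G'_u$, and replacing each ternary atom $G(a,b,c)$ by
$$\exists x\,(P_1(x,a)\wedge P_2(x,b)\wedge G'(x,c)).$$

The structures $\mathbf J'$ are axiomatized by finitely many such rules. They state that:

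- $P_1,P_2$ are graphs of total functions with $p_ip_j=p_j$;
- $x\mapsto(p_1x,p_2x)$ is a bijection onto $K^2$;
- the second argument of each $G'$, and both arguments of $G'_u$, lie in $K$.

So Lemma 4 applies to TGDs with equality. Put $\mathbf I_e=I(\mathbf A_e)'$.

Equality is defined in $I(\mathbf A_e)$ by $x\le y\wedge y\le x$. It is defined in $\mathbf I_e$ by saying that $x$ and $y$ have a common $P_1$-successor and a common $P_2$-successor. By Lemma 5, allowing equality makes no difference for either structure. This proves Theorem 2. ∎

*Proof of Corollary 3.* Theorems 1 and 2 reduce the finiteness of $W_e$ both to having a base and to having a weak base. This gives part 1 and the hardness in part 2.

The statement "$\Sigma$ is a weak base of $\mathbf A$" is $\Pi^0_1$: it quantifies universally over rules and finite structures, and truth in a finite structure is decidable. So having a weak base is $\Sigma^0_2$.

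Suppose that an algorithm as in part 3 existed. Then $W_e$ would be finite exactly when the algorithm halts on the $e$-th structure and its output is a weak base. This is the conjunction of a $\Sigma^0_1$ condition and a $\Pi^0_1$ condition, which contradicts $\Sigma^0_2$-completeness.

A bound as in part 4 would give such an algorithm: output all true rules up to that size. ∎

## 7. A small example and remaining questions

The existence question of [5] also has a very small counterexample. The retraction argument below is standard for reflexive graphs.

**Proposition 15.** Let $\mathbf P$ be the graph on $\{-1,0,1\}$ in which two vertices are adjacent if they differ by at most $1$, so that every vertex has a loop. Then $\mathbf P$ has no weak base of TGDs.

*Proof.* Let $\mathbf Y$ be a finite reflexive graph with a vertex $c$ adjacent to all vertices. For each vertex $v$, map $v$ to $1$, its non-neighbours to $-1$, and all other vertices to $0$. Together these maps embed $\mathbf Y$ as an induced subgraph of a power of $\mathbf P$. Sending every vertex outside the image to $c$ is a retraction. TGDs are preserved by products and retracts, so $\mathbf Y$ satisfies all TGDs true in $\mathbf P$.

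Let $\mathbf O_n$ be the complete reflexive graph on $2n$ vertices with a perfect matching removed. Any set of fewer than $n$ vertices misses a matched pair. Adding one vertex of that pair gives an induced subgraph $\mathbf Y$ as above. So $\mathbf O_n$ satisfies every TGD true in $\mathbf P$ that has fewer than $n$ universal variables. But it violates the TGD "any $2n$ vertices have a common neighbour", which is true in $\mathbf P$. ∎

Three questions are not settled here.

1. Having a base is $\Sigma^0_2$-hard and is $\Sigma^0_3$ by its definition. What is its exact degree?
2. Is it decidable whether a finite relational structure has a base for the TGDs without existential quantifiers?
3. Is the quasi-equational problem decidable for finite semigroups, or for finite lattices?
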